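# Perfect Sampling for Quantum Gibbs States up to a Sharp Computational Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the temperature at which high-precision sampling of measurement outcomes of a quantum Gibbs state becomes classically hard. For $k$-local Pauli Hamiltonians with total interaction strength at most $s$ on each qubit, the threshold is $\beta sk=\frac12\ln k\pm O(\ln\ln k)$. Below it we give a classical perfect sampler with expected time $O(k)$ per measured qubit. Above it, no classical algorithm reaches total variation error $\delta$ in time $\mathrm{poly}(n,\log(1/\delta))$ unless the polynomial hierarchy collapses, even for Gibbs states prepared by constant-depth quantum circuits. Earlier classical samplers for this class were approximate and required $\beta sk=O(1)$.

## 1 Introduction

A quantum system with Hamiltonian $H$ in equilibrium at inverse temperature $\beta$ is described by the Gibbs state $\rho=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$. The simplest experiment on this state measures every qubit. Reproducing the statistics of that experiment is classically easy when $\beta$ is small enough [19, 5]. At some constant values of $\beta$ it is classically hard, even for states that a quantum computer prepares efficiently [8, 16].

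Where does one regime end and the other begin? Putterman, Zlokapa and Cotler [15] studied this question for Hamiltonians of locality $k$ and strength $s$ per qubit. They showed that Gibbs states are unentangled for $\beta\le c/(sk)$, that this is tight up to the constant, and that in this range they can be sampled approximately in polynomial time. They also showed that partition functions with pinned qubits are free of zeros up to $\beta$ of order $\log k/(sk)$. They left two questions open. Does efficient classical sampling extend beyond the scale $1/(sk)$? And is sampling classically hard but quantumly easy somewhere in the range $1/(sk)\lesssim\beta\lesssim1/s$?

To answer these one must fix the accuracy. A *perfect* sampler has a random running time and outputs exactly the target distribution. A *high-precision* sampler reaches total variation error $\delta$ in worst-case time polynomial in the input size and $\log(1/\delta)$. The weakest usual guarantee allows time polynomial in $1/\delta$.

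We answer the first question positively with a linear-time sampler that is both perfect and high-precision. We answer the second positively for high-precision sampling. The two results meet at $\beta=(1+o(1))\ln k/(2sk)$ as $k\to\infty$.

### 1.1 Pauli Hamiltonians and perfect sampling

A *Pauli string* is a tensor product of the matrices $I,X,Y,Z$. Its *support* is the set of qubits with a non-identity factor, and its *weight* is the size of its support.

**Definition 1.** A *$(k,s)$-Hamiltonian* on $n$ qubits is a sum $H=\sum_a c_aP_a$, with real coefficients and distinct Pauli strings of weight between $1$ and $k$, such that $\sum_{a:\,i\in\operatorname{supp}P_a}|c_a|\le s$ for every qubit $i$.

There is no geometric assumption and no bound on the number of terms at a qubit. We write $\mu(y)=\langle y|\rho|y\rangle$ for $y\in\{0,1\}^n$. Unless stated otherwise, running times count operations on real numbers, including exponentials, logarithms and uniform draws from $[0,1]$.

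**Theorem 2.** *Let $H$ be a $(k,s)$-Hamiltonian and let $\beta>0$ satisfy*
$$\beta s\,(1+\beta sk)^2\,e^{2\beta sk}\le \tfrac1{25}.\tag{1}$$
*After preprocessing in time linear in the input, a classical algorithm simulates any adaptive sequence of single-qubit Pauli measurements on distinct qubits of $\rho$, with exactly the right joint distribution. The expected time per measurement is $O(k)$, with an absolute constant. In particular, it samples $\mu$ perfectly in expected time $O(kn)$.*

*A truncated version is a high-precision sampler for $\mu$ on a randomized Turing machine.*

Substituting into (1) gives explicit ranges.

**Corollary 3.** *For all large $k$, Theorem 2 applies whenever $\beta sk\le\frac12\ln k-2\ln\ln k$. For $k=2$ it applies whenever $\beta s\le0.03$.*

For large $k$ this range contains entangled Gibbs states [15], so it cannot be reached by sampling product states.

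### 1.2 Hardness above the threshold

The leading constant $\frac12$ is optimal.

**Theorem 4.** *There is an absolute constant $k_0$ with the following property. Fix $k\ge k_0$ and rationals $\beta,s>0$ with*
$$\beta sk\ge\tfrac12\ln k+2\ln\ln k .$$
*Then there is a family of $(k,s)$-Hamiltonians such that:*

1. *their Gibbs states are prepared exactly by quantum circuits of two-qubit gates, with ancillas, whose depth depends only on $k$;*
2. *if $\mu$ has a classical high-precision sampler on this family, then the polynomial hierarchy collapses to its third level.*

Hardness therefore begins well inside the phase connected to infinite temperature. For $s=1$, that phase extends to $\beta$ of order $k^{-1/2}$, and local expectations remain classically easy in that range [15].

**Remark 5.** Theorem 4 does not exclude samplers whose time is polynomial in $1/\delta$, nor perfect samplers with only an expected-time guarantee. The constant $k_0$ is large and we have not optimized it.

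### 1.3 Related work and future directions

#### Related work

Yin and Lucas [19] sampled high-temperature Gibbs states of bounded-degree Hamiltonians one qubit at a time, using a truncated cluster expansion. Bakshi, Liu, Moitra and Tang [5] proved that such states are mixtures of product states and sampled the mixture in polynomial time. Kiani [13] found the sharp separability threshold for Pauli Hamiltonians of bounded overlap degree and gave an approximate sampler below it. Rapidly mixing quantum samplers at high temperature appear in [17, 7].

The closest work is [15]. It identifies the order $\log k/(sk)$ as the zero-free radius of pinned partition functions, and it exploits the fact that Pauli factors must cancel inside a trace, as we do. Its authors note that a sampler at this scale would need an additional variance bound. We obtain such control by building estimators that are bounded with probability one. Randomized cluster expansions for quantum partition functions are also developed in [18].

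The hardness results of [8, 16] use noisy commuting circuits, building on Bremner, Jozsa and Shepherd [11] and Fujii and Tamate [12]. Bakshi, Moitra and Tan [6] use ancillas in strong fields to imitate a low temperature at a high one. These constructions do not make $\beta s$ small. We also cool with ancillas, but by postselection, at $\beta s$ of order $\ln k/k$.

Several of our tools are classical. Anand, Göbel, Pappik and Perkins [3] sample point processes perfectly by flipping coins whose bias is a ratio of partition functions, without evaluating the ratio. We treat ratios in the same way, but produce the coins with the Poisson estimator of an exponential [10, 9]. Michelen and Perkins [14] recursively express such ratios through integrals of one-point functions. Bounding a recursive perfect sampler by a subcritical branching process follows Anand and Jerrum [4].

#### Future directions

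The main remaining question is the threshold for constant total variation error. Our reduction postselects on exponentially rare outcomes and says nothing about it. One could also ask for the second-order term of the threshold, or for measurements in arbitrary product bases.

### 1.4 Outline of the paper

Section 2 explains the ideas informally, and Section 3 sets up notation and basic identities. Section 4 states the algorithm and shows that it terminates. Section 5 proves correctness. Section 6 bounds the running time and completes the proof of Theorem 2. Section 7 proves Theorem 4.

## 2 Intuition for the algorithm and the threshold

Throughout, write
$$x=\beta s,\qquad u=\beta sk .$$

We measure one qubit at a time. Given the earlier outcomes, the next one is $+1$ with probability $(1+m)/2$, where $m$ is a ratio of two partition functions. We never compute $m$. If a random variable $\xi\in[-1,1]$ has mean $m$, then a coin of bias $(1+\xi)/2$ has exactly the right law. So we need an estimator that is unbiased and bounded.

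### 2.1 Repairing defects

Expand $e^{-\beta H}$ into products of terms. A product contributes to the pinned partition function only if it is the identity on unmeasured qubits and diagonal on measured ones. A qubit where this fails is a *defect*, and some further term acting on that qubit must cancel it.

Because the qubit is prescribed, the choices for this term have total weight at most $x$, with no factor of $k$. Starting from the observable and repairing defects until none remain gives a closed list of $\ell$ strings, at a cost of $x^{\ell-1}$.

### 2.2 Ratios of partition functions

A closed list can be absorbed into the Hamiltonian: it flips the signs of some terms for part of the imaginary time. What remains is a ratio of partition functions. Its logarithm is an integral of one-point functions, which we estimate recursively.

Terms without defects have one-point functions of size about $1$. They notice the list only at qubits where a defect was created and later removed. There are at most $k\ell/2$ such qubits, and each costs a factor of about $e^{2x}$. The shortest list has $\ell=2$, so terms with defects have one-point functions of size at most about $xe^{2u}$. Up to logarithmic factors, the recursion then dies out when $e^{2u}<k$.

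### 2.3 Why the threshold is sharp

Postselect a block of about $k$ qubits in its state of highest energy, and let one term flip the whole block. Flipping it and flipping it back has relative weight about $x^2e^{2u}$.

Now let each qubit of a second block, when flipped, switch on one such excursion. Flipping the second block gains a factor of about $\exp(kx^2e^{2u})$. This becomes very large once $e^{2u}$ exceeds $k$, and we use it to impose a low effective temperature.

## 3 Preliminaries

In Sections 3–6 we assume (1).

### 3.1 Records and defects

A *record* consists of a set $A$ of measured qubits, bases $B_i\in\{X,Y,Z\}$ and outcomes $y_i\in\{\pm1\}$ for $i\in A$. Set $B_i=I$ for $i\notin A$, and let
$$\Pi=\prod_{i\in A}\frac{I+y_iB_i}{2}.$$
We fix a record. All our bounds are uniform in it.

Let $W$ be a Pauli string times a phase, with factor $W_i$ at qubit $i$. Its set of *defects* is
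$$\operatorname{def}(W)=\{i: W_i\notin\{I,B_i\}\}.$$
We call $W$ *frozen*, or of *type 0*, if it has no defect. Otherwise it is *active*, or of *type 1*. A term $a$ has the type of $P_a$. The following facts are checked qubit by qubit.

- **(F1)** If $W$ is active, then $\operatorname{tr}(\Pi W)=0$.
- **(F2)** If $W$ is frozen, then $\Pi W=\chi(W)\Pi$ for a scalar $\chi(W)$ of modulus $1$.
- **(F3)** Multiplying by a string with no defect at $i$ neither creates nor removes a defect at $i$.
- **(F4)** If a frozen string $P$ anticommutes with $W$, then $\operatorname{supp}P$ meets $\operatorname{def}(W)$.

### 3.2 Time-dependent partition functions

Let $J_a=\beta|c_a|$ and $J=\sum_aJ_a$. To *draw a term at $i$* means to output each $a$ with $i\in\operatorname{supp}P_a$ with probability $J_a/x$, and the symbol $\bot$ with the remaining probability.

A *profile* is a family $f=(f_a)$ of piecewise constant functions $f_a:[0,1]\to[-1,1]$. We write $\|f\|=\sup_{a,t}|f_a(t)|$. A *list* $L$ is a finite set of pairs $(P,t)$, where $P$ is a Pauli string and the times $t\in[0,1]$ are distinct. Let $W(L)$ be the product of its strings, with later times on the left. Define
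$$\mathcal Z(f;L)=\sum_{r\ge0}\frac1{r!}\sum_{a_1,\dots,a_r}\int_{[0,1]^r}\Big(\prod_{l=1}^rJ_{a_l}f_{a_l}(t_l)\Big)\operatorname{tr}\Big[\Pi\,W\big(L\cup\{(P_{a_l},t_l)\}_{l\le r}\big)\Big]\,d\mathbf t.\tag{2}$$
These numbers may be complex. Write $\mathcal Z(f)=\mathcal Z(f;\emptyset)$. When this is nonzero, put
$$\langle P,t\rangle_f=\mathcal Z(f;\{(P,t)\})/\mathcal Z(f).$$
For the constant profile $f^*_a=-\operatorname{sgn}c_a$, the series (2) is the exponential series, and so
$$\langle P,1\rangle_{f^*}=\frac{\operatorname{tr}(\Pi P\rho)}{\operatorname{tr}(\Pi\rho)}.\tag{3}$$

**Lemma 6.** *Let $f,g$ be profiles and $f^\lambda=(1-\lambda)f+\lambda g$.*

*(a) We have $|\mathcal Z(f;L)|\le e^J\operatorname{tr}\Pi$ and*
$$\frac{d}{d\lambda}\mathcal Z(f^\lambda;L)=\sum_aJ_a\int_0^1\big(g_a(t)-f_a(t)\big)\,\mathcal Z\big(f^\lambda;L\cup\{(P_a,t)\}\big)\,dt .$$

*(b) If $\mathcal Z(f^\lambda)\ne0$ for all $\lambda\in[0,1]$, then $\mathcal Z(g)/\mathcal Z(f)=e^{E_0+E_1}$, where*
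$$E_j=\sum_{a\text{ of type }j}J_a\int_0^1\!\!\int_0^1\big(g_a(t)-f_a(t)\big)\langle P_a,t\rangle_{f^\lambda}\,dt\,d\lambda .$$

*(c) If $i\in\operatorname{def}(W(L))$, and $f_a=0$ for every $a$ with $i\in\operatorname{def}(P_a)$, then $\mathcal Z(f;L)=0$.*

*(d) Let $W_t$ be the product of the strings of $L$ with times before $t$. Define $\operatorname{flip}(f,L)$ by negating $f_a(t)$ whenever $P_a$ anticommutes with $W_t$. If $W(L)$ is frozen, then*
$$\mathcal Z(f;L)=\chi(W(L))\,\mathcal Z(\operatorname{flip}(f,L)).$$

*Proof.* Every trace in (2) has modulus at most $\operatorname{tr}\Pi$. This gives the bound in (a) and justifies differentiating term by term. The formula in (a) follows by symmetry among the $r$ added pairs. Integrating the logarithmic derivative gives (b).

In (c), every product with a nonzero coefficient has a defect at $i$ by (F3), so its trace vanishes by (F1).

For (d), move the strings of $L$ to the left in each product, keeping their order. A term at time $t$ is crossed by exactly the strings in $W_t$, which produces the stated sign. Then apply (F2). ∎

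### 3.3 Constants

Set
$$\eta=2xe^{2u},\qquad M_0=e^{2u\eta},\qquad M_1=\eta,\qquad \Lambda=e^{u(M_0+2\eta)}.$$
Write $M(P)=M_j$ for a string of type $j$. Let $p_r=3\cdot4^{-r}$ for $r\ge1$. These numbers sum to $1$.

**Lemma 7.** *We have $\eta(1+u)^2\le0.08$, $u\eta\le0.02$ and $M_0\le1.05$. Moreover, $x^r\Lambda^{r+1}\le\eta p_r$ for all $r\ge1$.*

*Proof.* The first bound is (1), and the second follows from $(1+u)^2\ge4u$. Since $e^z\le1+1.03z$ on $[0,0.04]$, we get $M_0\le1+2.06u\eta\le1.05$. Hence
$$\ln\Lambda\le u+2.06\,\eta u(1+u)\le u+0.165 .$$
It follows that $x\Lambda\le1.18xe^u<\frac14$ and $x\Lambda^2\le1.4xe^{2u}<\frac34\eta$. Finally, $x^r\Lambda^{r+1}=x\Lambda^2(x\Lambda)^{r-1}$. ∎

## 4 The algorithm

Let $f$ be a profile, $P$ a string of weight at most $k$, and $t\in[0,1]$. The *repair walk* from $(f,P,t)$ starts with $L=\{(P,t)\}$, $\tilde f=f$ and $w=1$. While $W(L)$ is active, it performs the following step.

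1. Let $i$ be the smallest defect of $W(L)$. Draw a term $a$ at $i$, and draw $t',\lambda$ uniformly from $[0,1]$.
2. If $a=\bot$ or $i\notin\operatorname{def}(P_a)$, the walk dies.
3. Otherwise, multiply $w$ by $\tilde f_a(t')$. Then multiply $\tilde f_b$ by $\lambda$ for every $b$ with $i\in\operatorname{def}(P_b)$, and add $(P_a,t')$ to $L$.

The walk *closes* when $W(L)$ is frozen. Let $R$ be the number of steps until this happens, with $R=\infty$ if it never does.

On closing, multiply $w$ by $\chi(W(L))$ and set $g=\operatorname{flip}(\tilde f,L)$. Let $S_0$ be the set of qubits that are defects of at least two entries of $L$. Let $S_1$ be the union of the supports of the entries. Put
$$\alpha_j=2xM_j|S_j|,\qquad\alpha=\alpha_0+\alpha_1 .$$

**Lemma 8.** *We have*
$$\mathcal Z(f;\{(P,t)\})=\sum_{r\ge0}x^r\,\mathbb E\big[\mathbf 1_{R=r}\,w\,\mathcal Z(g)\big].\tag{4}$$
*Whenever the walk closes, the following hold.*

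*(a) $\|g\|\le\|f\|$ and $|w|\le\|f\|^R$.*

*(b) If a term $b$ has type $j$ and its support misses $S_j$, then $g_b=f_b$.*

*(c) $\alpha_0\le uM_0(R+1)$ and $\alpha_1\le2u\eta(R+1)$, so $e^\alpha\le\Lambda^{R+1}$. If $P$ is frozen, then $R=0$, $\alpha_0=0$ and $e^\alpha\le M_0$.*

*Proof.* Consider a state $(L,\tilde f)$ with smallest defect $i$. Let $\tilde f^\lambda$ be $\tilde f$ with all terms that have a defect at $i$ scaled by $\lambda$. Lemma 6(c) gives $\mathcal Z(\tilde f^0;L)=0$. Integrating Lemma 6(a) over $\lambda$ then yields
$$\mathcal Z(\tilde f;L)=x\,\mathbb E\Big[\mathbf 1_{a\neq\bot,\ i\in\operatorname{def}(P_a)}\,\tilde f_a(t')\,\mathcal Z\big(\tilde f^\lambda;L\cup\{(P_a,t')\}\big)\Big],$$
where the expectation is over one step.

Iterate this identity, and apply Lemma 6(d) to the walks that close. Walks still open after $N$ steps contribute at most $x^Ne^J\operatorname{tr}\Pi$. This tends to zero because $x\le1/25$, which proves (4).

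Part (a) is immediate. For (b), the scalings affect only active terms that contain a qubit of $S_1$. A term whose support misses $S_1$ also commutes with every $W_\tau$, $\tau\in[0,1]$. This settles type 1.

Now suppose a frozen term $b$ changes sign at time $\tau$. By (F4), some $i\in\operatorname{supp}P_b$ is a defect of $W_\tau$. By (F3), it is a defect of an entry earlier than $\tau$. Since $W(L)$ has no defect at $i$, it is also a defect of one of the remaining entries. Thus $i\in S_0$.

For (c), the list has $R+1$ entries of weight at most $k$. Hence $|S_1|\le k(R+1)$ and $|S_0|\le k(R+1)/2$. ∎

The sampler consists of three procedures. All random choices are independent.

> **Algorithm 1: Measure$(i,B)$**, for an unmeasured qubit $i$ and a Pauli matrix $B$ on $i$.
> 1. With probability $\eta$, set $\xi\leftarrow$ Estimate$(f^*,B,1)$. Otherwise set $\xi\leftarrow0$.
> 2. Output $+1$ with probability $(1+\operatorname{Re}\xi)/2$, and $-1$ otherwise. Add the result to the record.

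> **Algorithm 2: Estimate$(f,P,t)$.**
> 1. If $P$ is frozen, set $r=0$ and $p_0=1$. Otherwise draw $r\ge1$ with probability $p_r$.
> 2. Run the repair walk from $(f,P,t)$ for at most $r$ steps. Return $0$ unless $R=r$.
> 3. Return $\displaystyle w\cdot\frac{x^re^\alpha}{p_rM(P)}\cdot\text{Ratio}(f,g,S_0,S_1)$.

> **Algorithm 3: Ratio$(f,g,S_0,S_1)$.**
> 1. Set $\xi\leftarrow1$.
> 2. For each $j\in\{0,1\}$, make a Poisson$(\alpha_j)$ number of *proposals of type $j$*, each as follows.
>    - Draw $i\in S_j$ uniformly, a term $a$ at $i$, and uniform $t,\lambda\in[0,1]$.
>    - If $a=\bot$ or $a$ is not of type $j$, set $\xi\leftarrow0$.
>    - Otherwise multiply $\xi$ by $\displaystyle\frac{g_a(t)-f_a(t)}{2\,|S_j\cap\operatorname{supp}P_a|}\cdot\text{Estimate}\big((1-\lambda)f+\lambda g,\,P_a,\,t\big)$.
> 3. Return $\xi$.

By Lemmas 7 and 8(c), the fraction in line 3 of Algorithm 2 is at most $1$. The fraction in Algorithm 3 has modulus at most $1$ as well. So every returned value lies in the closed unit disc, and Algorithm 1 is well defined provided the recursion ends.

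To see that it ends, define the *size* $T$ of a call to Estimate. The call and each of its descendant calls contribute their value of $r+1$. Each proposal that makes no call contributes $1$.

**Lemma 9.** *Let $\theta=1/(100(1+u))$. For all arguments, $\mathbb E\,e^{\theta T}\le1.1$. In particular, Estimate terminates almost surely.*

*Proof.* Let $G_1=1.1$ and $G_0=\exp(\theta+0.2u\eta)$. Note that $e^\theta\le G_0\le G_1$.

Cut the recursion at depth $d$, and give size $1$ to the calls at that depth. We show by induction on $d$ that $\mathbb E\,e^{\theta T}\le G_j$ when $P$ has type $j$. Monotone convergence then proves the lemma. The case $d=0$ is clear.

By the induction hypothesis, a proposal of type $j$ contributes a factor of conditional mean at most $G_j$. Given a closed walk, all proposals together therefore contribute at most
$$\exp\big(\alpha_0(G_0-1)+\alpha_1(G_1-1)\big).$$
For frozen $P$, Lemma 8(c) gives $\mathbb E\,e^{\theta T}\le\exp(\theta+0.2u\eta)=G_0$.

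For active $P$, it gives $\mathbb E\,e^{\theta T}\le\sum_{r\ge1}p_rQ^{r+1}$, where
$$\ln Q=\theta+0.2u\eta+uM_0(G_0-1).$$
By Lemma 7, $\theta+0.2u\eta\le0.014$, so $G_0-1\le1.01(\theta+0.2u\eta)$. Therefore
$$\ln Q\le1.07(1+u)(\theta+0.2u\eta)\le1.07(0.01+0.016)<0.028 .$$
Hence $Q\le1.03$, and $\sum_{r\ge1}p_rQ^{r+1}=3Q^2/(4-Q)<1.1$. ∎

## 5 Proof of correctness

The goal of this section is the following statement.

**Theorem 10.** *For every profile $f$, string $P$ of weight at most $k$, and $t\in[0,1]$,*
$$\mathbb E\big[\mathrm{Estimate}(f,P,t)\big]=\langle P,t\rangle_f/M(P).$$

This implies that the sampler is exact. A Pauli matrix $B$ on an unmeasured qubit is active, so $M(B)=\eta$. By (3), Algorithm 1 outputs $+1$ with probability
$$\frac12+\frac{\operatorname{tr}(\Pi B\rho)}{2\operatorname{tr}(\Pi\rho)}.$$
This is the conditional probability of that outcome given the record.

We derive Theorem 10 from a bound on the true one-point functions.

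**Lemma 11.** *For every profile $f$ we have $\mathcal Z(f)\neq0$. Moreover, $|\langle P,t\rangle_f|\le M(P)$ for all $t$ and all strings $P$ of weight at most $k$.*

*Proof of Theorem 10.* Let $\mathrm{Estimate}_d$ be the procedure in which calls at depth $d$ return the exact value of the right-hand side. By Lemma 11, its output still lies in the unit disc. We show by induction that it has the claimed mean. For $d=0$ this holds by definition.

For the induction step, condition on a closed walk and consider one proposal of type $j$. A given term $a$ of that type is chosen with probability
$$\frac{|S_j\cap\operatorname{supp}P_a|}{|S_j|}\cdot\frac{J_a}{x}.$$
Terms of type $j$ that miss $S_j$ have $g_a=f_a$, by Lemma 8(b). The induction hypothesis then shows that the factor contributed by the proposal has mean
$$\frac1{2xM_j|S_j|}\sum_{a\text{ of type }j}J_a\int_0^1\!\!\int_0^1\big(g_a(t)-f_a(t)\big)\langle P_a,t\rangle_{f^\lambda}\,dt\,d\lambda=\frac{E_j}{\alpha_j}.$$
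If $S_j$ is empty, there are no such proposals and $E_j=\alpha_j=0$.

A product of Poisson$(\alpha_j)$ many independent factors with this mean has expectation $e^{E_j-\alpha_j}$. By Lemma 6(b), Ratio therefore has conditional mean $e^{-\alpha}\mathcal Z(g)/\mathcal Z(f)$. Consequently,
$$\mathbb E[\mathrm{Estimate}_d]=\frac1{M(P)\,\mathcal Z(f)}\sum_{r\ge0}x^r\,\mathbb E\big[\mathbf 1_{R=r}\,w\,\mathcal Z(g)\big],$$
which is the claimed value by (4).

Finally, run Estimate and $\mathrm{Estimate}_d$ with the same randomness. They agree unless the recursion reaches depth $d$. By Lemma 9, the probability of this tends to zero as $d\to\infty$. Both outputs are bounded, so the theorem follows. ∎

*Proof of Lemma 11.* Call $\sigma\in[0,1]$ *good* if the lemma holds for all $f$ with $\|f\|\le\sigma$. By (F1) and (F2), $0$ is good.

Let $\sigma$ be good and $\|f\|\le\sigma$. Applying Lemma 6(b) between the zero profile and $f$ gives
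$$|\mathcal Z(f)|\ge e^{-M_0J}\operatorname{tr}\Pi.\tag{5}$$

Next, consider a closed repair walk from $(f,P,t)$. By Lemma 8(a), the segment from $f$ to $g$ consists of profiles of norm at most $\sigma$. By Lemma 8(b),
$$|E_j|\le2\sigma\cdot x|S_j|\cdot M_j=\sigma\alpha_j .$$
Hence $|\mathcal Z(g)/\mathcal Z(f)|\le e^{\sigma\alpha}$. Inserting this into (4) and using Lemmas 7 and 8 yields
$$|\langle P,t\rangle_f|\le\begin{cases}M_0^{\sigma}&\text{if $P$ is frozen,}\\[2pt] \sum_{r\ge1}\sigma^rx^r\Lambda^{r+1}\le\sigma\eta&\text{if $P$ is active.}\end{cases}\tag{6}$$

By Lemma 6(a), $\mathcal Z(\cdot\,;L)$ is Lipschitz with constant $Je^J\operatorname{tr}\Pi$. Together with (5), this gives constants $\varepsilon_0,C>0$, independent of $\sigma$, with the following property. If $\sigma$ is good and $0<\varepsilon\le\varepsilon_0$, then every profile with $\|f\|\le\sigma+\varepsilon$ has $\mathcal Z(f)\ne0$ and satisfies (6) up to an additive error $C\varepsilon$. To see this, compare $f$ with $\sigma f/(\sigma+\varepsilon)$.

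Let $\sigma^*$ be the supremum of the good values. Letting good values increase to $\sigma^*$ shows that $\sigma^*$ is good. If $\sigma^*<1$, the bounds in (6) are strictly smaller than $M_0$ and $\eta$. Then $\sigma^*+\varepsilon$ is good for small $\varepsilon$, a contradiction. Thus $\sigma^*=1$. ∎

## 6 Efficiency of the algorithm

*Proof of Theorem 2.* Exactness was shown in Section 5.

**Preprocessing.** Store each string as a sorted list of its non-identity factors, and build an alias table for each qubit. This takes linear time. Afterwards, drawing a term at a qubit takes time $O(1)$.

**Cost of a call.** We claim that a call of size $T$ takes time $O(kT^2)$. Profiles are stored implicitly, through the lists and random numbers of the ancestor calls.

A walk changes $f_a(t)$ into $g_a(t)=\gamma f_a(t)$. Here $\gamma$ is a sign times a product of the numbers $\lambda$ drawn by the walk. If the list has $\ell$ entries, $\gamma$ is found in time $O(k\ell)$. Passing to a child call multiplies $f_a(t)$ by $1-\lambda+\lambda\gamma$, where $\lambda$ is the proposal's parameter. Going through all ancestors therefore evaluates a profile at one point in time $O(kT)$. There are $O(T)$ such evaluations.

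The product $W(L)$ and the sets $S_0,S_1$ are found by merging sorted lists in time $O(k\ell^2)$. Each intersection with $S_j$ costs $O(k\ell)$. A Poisson variable is generated in time proportional to one plus its value. This proves the claim.

**Expected time.** Lemma 9 gives $\mathbb E\,T^2=O((1+u)^2)$. Algorithm 1 calls Estimate only with probability $\eta$. Its expected time is thus $O(1+k\eta(1+u)^2)$, which is $O(k)$ by Lemma 7.

**High precision.** Abort, with an arbitrary output, if a call reaches size greater than $100(1+u)\ln(4n/\delta)$. By Lemma 9 and a union bound over the $n$ measurements, this has probability at most $\delta/2$. The truncated algorithm performs a number of operations polynomial in the input size and $\log(1/\delta)$.

Each random decision compares a uniform variable with polynomially many computed thresholds, or compares two times of which at least one is uniform. Each returned value is built from numbers in the unit disc by polynomially many products, halved differences and convex combinations. Rounding to $b$ bits therefore changes the output law by at most $2^{-b}$ times a polynomial. Polynomially many bits make this at most $\delta/2$. ∎

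## 7 Hardness above the threshold

In this section $k$ is large and $u\ge u_*:=\frac12\ln k+2\ln\ln k$. We first build the cooling gadget, then recall the noisy circuits to which it is attached.

### 7.1 The cooling gadget

Set
$$m=k-5,\qquad\varepsilon=1/\ln k,\qquad\kappa=\varepsilon s,\qquad h=(1-\varepsilon)s.$$
The gadget consists of disjoint blocks $C_0,C_1,\dots,C_m$ of $m$ qubits each. The qubits of $C_0$ are labelled $1,\dots,m$. Write $X(C)=\prod_{i\in C}X_i$ and $N_i=|1\rangle\langle1|_i$. For $\pi\in\{0,1\}$, define
$$G(\pi)=-\kappa\,\pi\,X(C_0)-\sum_{j=1}^m\Big(\kappa\,N_j\,X(C_j)+2h\sum_{i\in C_j}N_i\Big).$$
Let $|\mathbf 0\rangle$ denote the all-zero state.

**Lemma 12.** *We have $\langle\mathbf 0|e^{-\beta G(0)}|\mathbf 0\rangle=1$. For all large $k$, we have $F:=\langle\mathbf 0|e^{-\beta G(1)}|\mathbf 0\rangle\ge k$.*

*Proof.* The first claim holds because $G(0)|\mathbf 0\rangle=0$.

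For the second, let $D$ be a symmetric matrix with nonnegative entries such that $D|\mathbf 0\rangle=0$. Let $\bar X$ be a product of $X$ matrices. The function
$$\varphi(t)=\langle\mathbf 0|\bar Xe^{tD}\bar X|\mathbf 0\rangle$$
is nondecreasing for $t\ge0$. In the Dyson expansion of $e^{t(D+\kappa\bar X)}$ in powers of $\kappa$, all entries are nonnegative. Keeping orders zero and two gives, for $0<\tau\le t/2$,
$$\langle\mathbf 0|e^{t(D+\kappa\bar X)}|\mathbf 0\rangle\ge1+\kappa^2\!\!\iint_{0<t_1<t_2<t}\!\!\varphi(t_2-t_1)\,dt_1\,dt_2\ge1+(\kappa\tau)^2\varphi(t-2\tau).\tag{7}$$

Apply (7) to a single block $C_j$ with $j\ge1$, taking $D=2h\sum_{i\in C_j}N_i$ and $\bar X=X(C_j)$. Denote the left-hand side by $\psi(t)$. Since $\varphi(t)=e^{2hmt}$,
$$\psi(t)\ge1+(\kappa\tau)^2e^{2hm(t-2\tau)}.$$

Now apply (7) with $D=-G(0)$ and $\bar X=X(C_0)$. This $D$ preserves the all-one state of $C_0$, and in that state the other blocks evolve independently. So $\varphi(t)=\psi(t)^m$. With $\tau=\varepsilon\beta/4$ we obtain
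$$F\ge(\kappa\tau)^2\Big(1+(\kappa\tau)^2e^{2hm(\beta-4\tau)}\Big)^m .$$

We have $\kappa\tau=\varepsilon^2u/(4k)\ge1/(8k\ln k)$. For large $k$, we also have
$$2hm(\beta-4\tau)=2u(1-\varepsilon)^2\,\frac mk\ge2u_*\Big(1-2\varepsilon-\frac5k\Big)\ge2u_*-3 .$$
Since $e^{2u_*}=k\ln^4k$, it follows that
$$\ln F\ge m\ln\Big(1+\frac{\ln^2k}{64e^3k}\Big)-2\ln(8k\ln k).$$
The right-hand side grows like $\ln^2k$, so it exceeds $\ln k$ for large $k$. ∎

### 7.2 Noisy commuting circuits with postselection

Write $\mathsf H$ for the Hadamard gate and $\mathsf T=\operatorname{diag}(1,e^{i\pi/4})$. A *marked graph* is a graph of maximum degree at most $3$ on a vertex set $V$, with some vertices marked. It defines the constant-depth circuit
$$U=\mathsf H^{\otimes V}\Delta\,\mathsf H^{\otimes V},$$
where $\Delta$ applies $\mathrm{CZ}$ to every edge and $\mathsf T$ to every marked vertex. Let $\nu_q$ be the law of a computational-basis measurement of $U|e\rangle$, where $e\in\{0,1\}^V$ has independent Bernoulli$(q)$ entries.

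We use three published results.

- **Postselection [1].** Every language in PP is decided with error at most $0.1$ by polynomial-time uniform circuits of Hadamard, Toffoli and NOT gates, conditioned on an output event of positive probability.
- **The threshold theorem [2].** There is a constant $\epsilon_0>0$ with the following property. Given such a circuit of size $S$ and $\epsilon>0$, one can construct in time $\mathrm{poly}(S,\log(1/\epsilon))$ a circuit of Clifford and Toffoli gates, with fresh ancillas and no intermediate measurements, and an efficient classical decoder. If its locations fail independently with probability at most $\epsilon_0$, the decoded output is within total variation distance $\epsilon$ of the ideal output.
- **Collapse [11].** If $\mathrm{PP}\subseteq\mathrm{PostBPP}$, the polynomial hierarchy collapses to its third level.

The next lemma is essentially due to Fujii and Tamate [12]. We derive the form we need.

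**Lemma 13.** *There is an absolute constant $q_0>0$ with the following property. For every language in PP, a polynomial-time algorithm maps each instance to a marked graph and efficiently decidable sets $\mathcal P,\mathcal A\subseteq\{0,1\}^V$. For all $q\le q_0$, we have $\nu_q(\mathcal P)>0$. Moreover, $\nu_q(\mathcal A\mid\mathcal P)$ is at least $3/4$ on yes-instances and at most $1/4$ on no-instances.*

*Proof.* Take the postselected circuit, of size $S$. Its postselection probability is a positive multiple of $2^{-S}$. Apply the threshold theorem with $\epsilon=2^{-S}/100$.

Rewrite each gate of the result exactly with $O(1)$ gates $\mathsf H,\mathsf T,\mathrm{CZ}$. Insert $\mathsf H\mathsf H$ at both ends of every wire, and on the affected wires after every $\mathsf T$ and $\mathrm{CZ}$. Call the part of a wire between consecutive Hadamard gates a *segment*. Each segment contains at most one gate.

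Let $V$ be the set of segments. Join consecutive segments of a wire, join segments that share a $\mathrm{CZ}$, and mark segments that contain a $\mathsf T$. This gives a marked graph.

Applying $\mathrm{CZ}$ to $|\phi\rangle|+\rangle$ and projecting the first qubit onto $|+\rangle$ leaves $2^{-1/2}\mathsf H|\phi\rangle$. This is the Hadamard gadget of [11]. Apply it along each wire to
$$U|e\rangle=\mathsf H^{\otimes V}\Delta\,Z^e\,|+\rangle^{\otimes V}.$$
It shows that all non-final segments have outcome $0$ with a positive probability that does not depend on $e$. Given this event and $e$, the final segments reproduce the output of the circuit with a $Z$ error in each segment $v$ that has $e_v=1$.

Thus the conditioning leaves the errors independent. Charge each error to the location containing the Hadamard gate that opens its segment. Each location is charged for $O(1)$ segments, so locations fail independently with probability $O(q)$. For small $q_0$ this is at most $\epsilon_0$.

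Let $\mathcal P$ require that all non-final outcomes are $0$ and that the decoded output passes the postselection. Let $\mathcal A$ require that the decoded output accepts. Our choice of $\epsilon$ changes the conditional acceptance probability by less than $0.05$, which proves the lemma. ∎

### 7.3 Proof of Theorem 4

Given a marked graph, attach a copy $G_v$ of the gadget to every vertex $v$. Let $K_v=UZ_vU^\dagger$. Define
$$H=\sum_{v\in V}G_v\Big(\frac{I+K_v}2\Big),$$
where the projector replaces $\pi$, and discard the multiple of the identity. These Hamiltonians form our family.

**Locality and strength.** The operator $\Delta X_v\Delta^\dagger$ is $X_v$ or $(X_v+Y_v)/\sqrt2$, multiplied by $Z$ on the neighbours of $v$. So $K_v$ is a combination of at most two strings supported on $v$ and its neighbours, with coefficients of total modulus at most $\sqrt2$. Every term of $H$ therefore has weight at most $m+4=k-1$.

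The strength at a qubit is:

- $\kappa+h=s$ in a block $C_j$ with $j\ge1$;
- at most $\kappa(1+\sqrt2)/2+\kappa/2\le2\kappa$ in a block $C_0$;
- at most $4\cdot\kappa\sqrt2/2\le3\kappa$ on $V$.

For large $k$ we have $3\kappa\le s$, so $H$ is a $(k,s)$-Hamiltonian.

**Quantum preparation.** Conjugating by $U$ replaces $(I+K_v)/2$ by $|0\rangle\langle0|_v$. Hence
$$\rho=U\Big(\bigotimes_{v\in V}\omega_v\Big)U^\dagger,\qquad\omega_v\propto|0\rangle\langle0|_v\otimes e^{-\beta G(1)}+|1\rangle\langle1|_v\otimes e^{-\beta G(0)}.\tag{8}$$
Each $\omega_v$ is a state on $1+m+m^2$ qubits. Preparing purifications of these states in parallel and then applying $U$ proves part 1.

**Classical hardness.** Let $\mathcal G$ be the event that every gadget qubit has outcome $0$. By (8) and Lemma 12, the outcomes on $V$ conditioned on $\mathcal G$ have law $\nu_q$, where
$$q=\frac1{1+F}\le\frac1k .$$
For large $k$ this is at most $q_0$.

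Fix a language in PP, and use the marked graph from Lemma 13. Then $\mu(\mathcal A\mid\mathcal G\cap\mathcal P)$ is at least $3/4$ on yes-instances and at most $1/4$ on no-instances.

Since $\|H\|\le sn$, every outcome has probability at least $\zeta=2^{-n}e^{-2\beta sn}$. In particular, $\mu(\mathcal G\cap\mathcal P)\ge\zeta$. Run the assumed sampler with $\delta\le\zeta/100$, which takes polynomial time. Postselect on $\mathcal G\cap\mathcal P$ and accept on $\mathcal A$. The conditional acceptance probability differs from the true one by less than $0.05$. Thus $\mathrm{PP}\subseteq\mathrm{PostBPP}$, and part 2 follows. ∎

**Remark 14.** Two changes of convention do not affect the hardness result.

First, the coefficients above are fixed computable reals. If the sampler requires rational input, round them toward zero to polynomially many bits. The resulting Hamiltonian $H'$ has a Gibbs state within trace norm $2\beta\|H-H'\|$ of $\rho$, and this error can be absorbed into $\delta$.

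Second, [15] also assumes $|c_a|\le1$, which is automatic when $s\le1$. For $s>1$, split each term into $\lceil s\rceil$ equal parts and multiply each part by $Z$ on a new qubit. The weights remain at most $k$, and the strength remains at most $s$. Postselecting the new qubits on $0$ recovers the original Hamiltonian.
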